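\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-main}{Theorem~\ref{thm:main}}
\newtheorem*{theorem-vr}{Theorem~\ref{thm:vr}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vr}[2]{\mathrm{VR}(#1;#2)}
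\newcommand{\vrm}[2]{\mathrm{VR}^m(#1;#2)}

\begin{document}

\title{Short curves on the sphere, polynomials, and metric thickenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sign patterns on the circle with a bounded number of sign changes form spheres of trigonometric polynomials, and these spheres also describe the metric thickenings of the circle. We prove a two-dimensional analogue in every degree. For $2\pi d<L\le 2\pi(d+1)$, the space of subsets of the round $2$-sphere with perimeter less than $L$ is weakly homotopy equivalent to the unit sphere in the space of polynomials of degree at most $d$. Hence the mod $2$ cycles of length less than $L$ have the weak homotopy type of $\RP^{(d+1)^2-1}$. We obtain the corresponding result for both homology classes of the projective plane.

This determines every sublevel set of the length functional. It contains the formula of Chodosh and Mantoulidis for the widths of the sphere, with a proof that uses no differential equations. As an application we map the Vietoris--Rips thickenings of the $2$-sphere equivariantly to spheres of odd polynomials, which improves the lower bounds on Gromov--Hausdorff distances from the $2$-sphere to spheres of high dimension.
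\end{abstract}

\maketitle

\section{Introduction}

A trigonometric polynomial of degree $d$ changes sign at most $2d$ times around the circle. This fact has a topological converse: the $\pm1$-valued functions on the circle with at most $2d$ sign changes form a sphere of dimension $2d$, as do the trigonometric polynomials of degree at most $d$ and norm one~\cite{Tab}. The same spheres, for odd functions, govern the Vietoris--Rips thickenings $\vrm{S^1}{r}$. Adams, Bush, and Frick~\cite{ABF} mapped each thickening to a sphere of raked trigonometric polynomials, realized as the boundary of an orbitope. This map shows that their Borsuk--Ulam theorem for the circle is sharp. They conjectured that the thickening has the homotopy type of this sphere, and Moy~\cite{Moy} proved it.

Does anything so exact survive on the $2$-sphere? The literal statement does not. The first new homotopy type of $\vrm{S^2}{r}$ is the threefold suspension of $\mathrm{SO}(3)/A_4$~\cite{AAF}, and the critical values of the diameter accumulate below $\pi$~\cite{MW}. In this paper we show that the exact statement does hold, in every degree, when the number of sign changes is replaced by the \emph{length} of the curve along which the sign changes. We now state this result and its consequences.

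\subsection*{Short curves and polynomials.}

We treat three \emph{symmetry types} of functions on the unit sphere $S^2$ at once: unrestricted, even, and odd. Fix one of them. Let $\cZ$ be the space of measurable functions $u\colon S^2\to\{\pm1\}$ of this type, with the $L^1$ metric, and let $\len(u)$ be the perimeter of the set $\{u=1\}$. Put
\[\cZ_L=\{u\in\cZ\mid \len(u)\le L\},\qquad \cZ_{<L}=\varinjlim_{L'<L}\cZ_{L'}.\]
As in min-max theory, a compact family in $\cZ_{<L}$ is thus an $L^1$-continuous family whose lengths have supremum less than $L$.

Let $d\ge0$, where $d$ is even for the even type and odd for the odd type. Let $P_d$ be the space of functions of the given type that are restrictions to $S^2$ of polynomials of degree at most $d$, and let $\Sigma_d$ be its unit sphere. Write $d^+$ for the next available degree. So
\[(\dim P_d,\ d^+)=\begin{cases}\bigl((d+1)^2,\ d+1\bigr)&\text{for the unrestricted type,}\\[2pt] \bigl(\binom{d+2}{2},\ d+2\bigr)&\text{for the even and odd types.}\end{cases}\]
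By the Crofton formula, $f\mapsto\sign(f)$ maps $\Sigma_d$ into $\cZ_{2\pi d}$.

\begin{theorem}\label{thm:main}
For each symmetry type and for $2\pi d<L\le 2\pi d^+$, the map $\sign\colon\Sigma_d\to\cZ_{<L}$ is a weak homotopy equivalence.
\end{theorem}

In other words, a family of regions with perimeters below $L$, depending on any number of parameters, can be deformed into a family defined by polynomials of degree at most $d$ while the perimeters stay below $L$. The resulting family of polynomials is unique up to homotopy.

\subsection*{Spaces of cycles.}

Identifying $u$ with $-u$ gives a space of mod $2$ flat $1$-cycles. We topologize its strict sublevel sets as above.

\begin{corollary}\label{cor:cycles}
For $2\pi d<L\le2\pi(d+1)$, the space of mod $2$ cycles of length less than $L$ in $S^2$ is weakly homotopy equivalent to $\RP^{(d+1)^2-1}$. For $\pi d<L\le\pi(d+2)$, the space of mod $2$ cycles of length less than $L$ in the round $\RP^2$, in the homology class $d\bmod 2$, is weakly homotopy equivalent to the space $\RP^{d(d+3)/2}$ of real plane curves of degree $d$.
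\end{corollary}

Without a bound on length, each of these spaces is weakly equivalent to $\RP^\infty$~\cite{Alm}. Gromov~\cite{Gro} and Guth~\cite{Guth} began the study of how this topology is filtered by volume, using algebraic cycles as model families. The $p$-width $\omega_p$ is the length at which the $p$th cohomology class of $\RP^\infty$ first becomes nonzero. Aiex~\cite{Aiex} computed $\omega_p(S^2)$ for $p\le8$. Chodosh and Mantoulidis~\cite{CM} proved that $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$ for all $p$, using the integrability of the sine-Gordon equation, and Marx-Kuo~\cite{MK} treated null-homologous cycles in $\RP^2$.

These formulas follow from Corollary~\ref{cor:cycles}, and we do not use them. The widths concern only the classes that survive to $\RP^\infty$. They allow any amount of further topology, such as might be created by stationary nets that are not unions of great circles. Theorem~\ref{thm:main} says that there is none.

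\subsection*{Metric thickenings of the $2$-sphere.}

A subset of $S^2$ of diameter less than $\pi$ can be separated from its antipodal copy by a curve of controlled length. Together with the odd case of our results, this gives a two-dimensional version of the orbitope map of~\cite{ABF}.

\begin{theorem}\label{thm:vr}
Let $d$ be odd and $r<\pi-\frac{4}{d+2}$. Then there is a continuous odd map $\vrm{S^2}{r}\to S^{\binom{d+2}{2}-1}$.
\end{theorem}

Let $c_{2,k}$ be the infimum of the scales $r$ for which there is an odd map $S^k\to\vr{S^2}{r}$. By~\cite{Poly}, this is the sharp lower bound for the modulus of discontinuity of an odd function $S^k\to S^2$, and $2\,d_{\mathrm{GH}}(S^2,S^k)\ge c_{2,k}$. Theorem~\ref{thm:vr} and the Borsuk--Ulam theorem give
\[2\,d_{\mathrm{GH}}(S^2,S^k)\ \ge\ c_{2,k}\ \ge\ \pi-\frac4{d+2}\qquad\text{for $d$ odd and }k\ge\binom{d+2}2.\]
Thus $\limsup\sqrt k\,(\pi-c_{2,k})\le\sqrt8\approx2.83$. The bound from coverings of $\RP^2$ is approximately $3.11$, and projective codes show that the constant cannot go below approximately $2.69$~\cite{ABF2,Poly}. See~\cite{LMW} for the current state of these problems in other dimensions.

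\subsection*{Sign changes along great circles.}

Theorem~\ref{thm:main} comes from a finite statement. Take at least $d+2$ great circles, no three through a point. Let $V$ be a finite set of points on them that contains all crossings and at least $2d+4$ points of each circle. The sign patterns on $V$ are the corners of a cube. The \emph{degree} of a face of this cube along a circle is half the largest number of sign changes that one of its corners has around that circle.

\begin{theorem}\label{thm:finite}
The union of the faces that have degree at most $d$ along at least one circle is homotopy equivalent to $\Sigma_d$. So is the union of the faces that have degree at most $d$ along all but at most $d$ circles.
\end{theorem}

The key observation is that moving a circle across the crossing of two others changes no homotopy type defined by bounds on degrees. We may therefore slide any circle next to any other. In that position, a sign pattern can be divided by a linear form as though it were a polynomial.

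\section{Preliminaries and related work}

\subsection*{Conventions on symmetry}

For the even and odd types, all finite point sets are antipodally symmetric, and antipodal points are added, deleted, and given values in pairs. Spaces of functions carry the involution $u\mapsto-u$, and a map is \emph{odd} if it commutes with the involutions.

\subsection*{Length}

We use the basic theory of functions of bounded variation~\cite{AFP}. The perimeter measure of $u\in\cZ$ is $\mu_u=\frac12|Du|$, and $\len(u)$ is its total mass. The mass of an open set is lower semicontinuous in $u$, and each $\cZ_L$ is compact. For a great circle $C$, let $\deg_C(u)$ be half the essential number of sign changes of $u$ on $C$. The Crofton formula reads
\[\len(u)=2\pi\int\deg_C(u)\,dC,\]
where $dC$ is the invariant probability measure. It holds for every $u\in\cZ$, with both sides possibly infinite. Indeed, the corresponding identity between total variations holds for smooth functions, and both of its sides are lower semicontinuous and do not increase under averaging over rotations.

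A nonzero $f\in P_d$ either vanishes on a given great circle or has at most $2d$ zeros on it, counted with multiplicity. By intersecting with a generic great circle, we see that $f$ vanishes on at most $d$ great circles.

\subsection*{Homotopy tools}

We use three standard facts about finite complexes; see~\cite{Bjo}.
\begin{enumerate}
\item[(G)] A map between unions of corresponding subcomplexes is a homotopy equivalence if it restricts to one on each piece and on each intersection of pieces. In particular, a union of contractible subcomplexes is contractible if all their intersections are.
\item[(F)] Let $X\subseteq X'$ be subcomplexes of a product of cubes $Q\times Q'$. The \emph{fiber} $X_\sigma$ over a face $\sigma$ of $Q$ is the union of the faces $\tau$ with $\sigma\times\tau\subseteq X$. If every inclusion $X_\sigma\subseteq X'_\sigma$ is a homotopy equivalence, then so is $X\subseteq X'$. This follows from (G) by adding the faces of $Q$ one at a time.
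\item[(Q)] An order-preserving map of finite posets is a homotopy equivalence if the preimage of every principal lower ideal is contractible (Quillen's fiber theorem).
\end{enumerate}

\subsection*{Metric thickenings}

The simplices of the Vietoris--Rips complex $\vr{S^2}{r}$ are the finite sets of geodesic diameter at most $r$. The thickening $\vrm{S^2}{r}$ consists of the probability measures on such sets, with the $1$-Wasserstein metric~\cite{AAF}. The antipodal map acts on both spaces, and the natural map from the complex to the thickening is continuous and odd.

\subsection*{Earlier work behind the method}

Our degree is a cyclic form of the upper sign variation of Gantmacher and Krein. The topology of sign vectors of bounded variation along a single line is studied by Machacek~\cite{Mac}. The odd case $d=1$ of Theorem~\ref{thm:finite} is a close relative of the theorem of Sturmfels and Ziegler~\cite{SZ} that extension spaces of pseudoline arrangements are homotopy $2$-spheres. Measuring length by crossings with a system of curves, and simplifying the system by triangle moves, is the basis of Cossarini's discrete Finsler surfaces~\cite{Cos}. Using such moves to bring two lines together is modeled on Baxter's star--triangle argument~\cite{Bax}. Section~\ref{ssec:local} is a simple instance of Almgren--Pitts interpolation; compare~\cite{Alm,GL}.

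\section{Sign changes along an arrangement of great circles}\label{sec:finite}

Fix a positive integer $T$. An \emph{arrangement} is a finite set $\cA$ of great circles, no three through a point, together with a finite set $V$ of \emph{vertices} on them. We require $V$ to contain all crossings and at least $2T+2$ points of each circle. Let $Q(V)$ be the cube of functions $V\to[-1,1]$ of the given symmetry type. We record a face by a sign vector $\sigma\colon V\to\{+,-,0\}$, whose zeros mark the free coordinates.

Define $\deg_C(\sigma)$ as in the introduction. We use the same notation for sign vectors on subsets of $V$. Degrees do not increase when we pass to a subface or delete vertices. They are even for the even type and odd for the odd type. If $\sigma$ vanishes on $V\cap C$, then $\deg_C(\sigma)\ge T$. Otherwise the nonzero entries cut $C$ into \emph{gaps}. A gap with end values $x,y$ and $z$ zeros between them contributes
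\begin{equation}\label{eq:gap}
z\quad\text{if } y=(-1)^zx,\qquad\qquad z+1\quad\text{otherwise}
\end{equation}
to $2\deg_C(\sigma)$. In particular, $\sigma$ then has at most $2\deg_C(\sigma)$ zeros on $C$.

A \emph{budget} is a vector $b=(b_C)_{C\in\cA}$ whose entries are integers less than $T$, or $\infty$. Let $X(b)\subseteq Q(V)$ be the subcomplex of faces with $\deg_C(\sigma)\le b_C$ for all $C$. Note that $X(b)\cap X(b')=X(\min(b,b'))$. For a set $\cD$ of budgets, put $X(\cD)=\bigcup_{b\in\cD}X(b)$.

We first show that extra vertices do not matter.

\begin{lemma}\label{lem:insert}
Let $\sigma$ be a nonzero sign vector on a finite subset of a great circle $C$.
\begin{enumerate}[(a)]
\item Insert a vertex $p$ into a gap, separated by $z$ zeros from an end with value $x$. Giving $p$ the value $s_p=(-1)^zx$ leaves the contribution of the gap unchanged. The values $-s_p$ and $0$ give equal contributions, which are at least as large.
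\item Suppose $\deg_C(\sigma)\le a$, and let $W\subseteq C$ be a finite set of new vertices. The faces $\tau$ of $Q(W)$ with $\deg_C(\sigma,\tau)\le a$ form a contractible complex.
\item If a vertex is added to an arrangement, then forgetting the new coordinate is a homotopy equivalence on every $X(\cD)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let there be $z'$ zeros between $p$ and the other end of the gap, which has value $y$. With the value $s_p$, the first new gap contributes $z$. The second contributes $z'$ if $y=(-1)^{z+z'}x$, and $z'+1$ otherwise. The sum agrees with~\eqref{eq:gap}. The value $-s_p$ cannot give less, because deleting a vertex does not increase the count, and the value $0$ gives the larger of the two contributions. This proves (a).

Hence the values at $p$ that respect a bound already satisfied by $\sigma$ form either the point $s_p$ or the whole interval $[-1,1]$. Part (b) follows from (F) by inserting vertices one at a time. Part (c) follows from (F) and (G), since a face of degree less than $T$ along $C$ does not vanish on $C$.
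\end{proof}

The next lemma says that the positions of the circles do not matter either.

\begin{lemma}\label{lem:move}
Suppose two arrangements differ in the position of one circle, and possibly in their vertices. Then their complexes $X(\cD)$ are joined by a zigzag of homotopy equivalences that commute with the inclusions given by enlarging $\cD$.
\end{lemma}

\begin{proof}
Move the circle along a generic path. The cyclic orders of the crossings change only when it passes through a crossing of two other circles. At that moment two small antipodal triangles turn over: on each of their six sides, the two endpoints exchange places in the cyclic order. By Lemma~\ref{lem:insert}(c), it suffices to treat one such move, with no further vertices on the six sides. Let $\Delta$ be the set of vertices of the two triangles.

Orient the circles, so that a corner of $Q(\Delta)$ gives an ordered pair of signs on each side. A \emph{labeling} $t$ assigns to each side, compatibly with the symmetry type, one of the five sets
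\[\{++\},\quad\{--\},\quad\{++,--,-+\},\quad\{++,--,+-\},\quad\{++,--,-+,+-\}.\]
Order labelings by inclusion. Let $K(t)\subseteq Q(\Delta)$ be the union of the faces all of whose corners give pairs allowed by $t$. Define $K'(t)$ in the same way after the move. A three-element label imposes an inequality between the two endpoints of its side, and the move reverses that inequality. Call $t$ \emph{admissible} if no triangle carries both labels $\{++\}$ and $\{--\}$, and no triangle carries three inequalities running cyclically. This condition is the same before and after the move.

If $t$ is admissible, then $K(t)$ and $K'(t)$ are contractible. It is enough to check this for one triangle. If a side has the label $\{++\}$, then two coordinates equal $+$ and the third is allowed to equal $+$, so the complex is a point or an edge. The label $\{--\}$ is similar. Otherwise the corners are constrained only by an acyclic system of inequalities. We then move the coordinates to $+1$ one at a time, each after all those required to be at least as large. This contraction stays in the complex.

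Each face $\tau$ of $Q(\Delta)$ has a smallest labeling $t(\tau)$ with $\tau\subseteq K(t(\tau))$, and this labeling is admissible. Indeed, labels $\{++\}$ and $\{--\}$ would conflict at a common vertex. Three cyclic inequalities would make every corner of $\tau$ constant on the triangle, so that $\tau$ would have no zero there and the smallest labels would be singletons.

Let $\mathcal P$ be the poset of pairs $(\sigma,t)$, with $\sigma$ a face of $Q(V\setminus\Delta)$ and $t$ admissible. Define $\deg_C(\sigma,t)$ by maximizing over the corners of $\sigma$ and over the pairs that $t$ allows on the sides in $C$. These degrees define subposets $\mathcal P(\cD)$, which are the same before and after the move. We have
\[\deg_C(\sigma,t(\tau))=\deg_C(\sigma,\tau).\]
To see this, note that $t(\tau)$ adds only constant pairs, and only on sides where $\tau$ already allows a mixed pair. Replacing a mixed pair by a constant one has the effect of deleting a vertex.

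So $(\sigma,\tau)\mapsto(\sigma,t(\tau))$ is an order-preserving map from the face poset of $X(\cD)$ to $\mathcal P(\cD)$. The preimage of the ideal below $(\sigma,t)$ is the face poset of $\sigma\times K(t)$, which is contractible. By (Q), the map is a homotopy equivalence. The same argument applies after the move.
\end{proof}

For $J\subseteq\cA$, let $X_J^e$ be the union of the faces of degree at most $e$ along some circle of $J$. A polynomial of degree $e$ cannot vanish on $e+1$ great circles. The following is the homotopical counterpart of this fact.

\begin{proposition}\label{prop:divide}
Let $C_1\in\cA$, let $J\subseteq\cA\setminus\{C_1\}$, and let $e$ be an integer with $e<|J|$ and $e<T$. If $b_{C_1}\le e$, then the inclusion $X(b)\cap X_J^e\subseteq X(b)$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
We use induction on $e$, for all symmetry types together. For $e<0$ both complexes are empty. Let $e\ge0$, choose $C_0\in J$, and write $b=(c,b_0)$, where $b_0$ is the budget of $C_0$ and $c$ is a budget for $\cA'=\cA\setminus\{C_0\}$. We may assume $b_0>e$.

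\smallskip
\emph{Step 1: moving $C_0$ next to $C_1$.}
By Lemma~\ref{lem:move} we may take $C_0$ very close to $C_1$. Let $P$ be the set of crossings on $C_0$, and let $V'=V\setminus C_0$. If $p\in P$ lies on a circle $C\ne C_1$ of $\cA'$, let $q(p)$ be the nearby point of $C\cap C_1$. If $p\in C_0\cap C_1$, let $q(p)$ be a new vertex of $C_1$ right next to $p$. Then $q\colon P\to V'\cap C_1$ is injective and preserves cyclic order. Place the remaining vertices so that $p$ and $q(p)$ are always consecutive, and so that each circle of $\cA'$ has at least $2T+2$ vertices on each side of $C_0$.

We have $Q(V)=Q(V')\times Q(V\cap C_0)$. Let $\Phi(a)\subseteq Q(V\cap C_0)$ consist of the faces of degree at most $a$ along $C_0$. Let $R(c)\subseteq Q(V')$ consist of the faces $\sigma$ with $\deg_C(\sigma,0)\le c_C$ for all $C\in\cA'$. These are the faces that leave the values on $C_0$ completely free.

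\smallskip
\emph{Step 2: dividing by a linear form.}
Let $\ell$ be a linear form that vanishes on $C_0$. For $C\in\cA'$ we have
\[\deg_C(\sigma,0)=\deg_C(\sigma\cdot\sign(\ell))+1.\]
Indeed, fix a corner of $\sigma$, and consider one of the two points of $C\cap C_0$. If its two neighbors on $C$ have equal signs, then the free coordinate allows two sign changes, and multiplication by $\sign(\ell)$ produces one. If they have opposite signs, these numbers are one and zero.

Thus multiplication by $\sign(\ell)$ identifies $R(c)$ with the complex $X(c-1)$ of the arrangement $(\cA',V')$, with the even and odd types exchanged. Let $\cE$ be the set of budgets $c'\le c$ with $c'_C\le e$ for some $C\in J\setminus\{C_0\}$. By induction,
\begin{equation}\label{eq:ind}
R(\cE)\subseteq R(c)\ \text{ is a homotopy equivalence,}
\end{equation}
where $R(\cE)=\bigcup_{c'\in\cE}R(c')$.

\smallskip
\emph{Step 3: comparing $C_0$ with $C_1$.}
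We claim that for every $c'\le c$ the inclusion
\begin{equation}\label{eq:adj}
X(c',e)\cup\bigl(R(c')\times\Phi(b_0)\bigr)\ \subseteq\ X(c',b_0)
\end{equation}
is a homotopy equivalence. We apply (F) over a face $\sigma$ of $Q(V')$. Let $A$ be the complex of faces $\tau$ of $Q(V\cap C_0)$ with $\deg_C(\sigma,\tau)\le c'_C$ for all $C\in\cA'$. If $\sigma\subseteq R(c')$, or if $A$ is empty, the two fibers coincide. In the remaining case they are $A\cap\Phi(e)$ and $A\cap\Phi(b_0)$. We show that $A\cap\Phi(a)$ is then contractible for every $a\ge e$.

Define a sign $s_p$ for each $p\in P$ as follows. Let $C$ be the circle of $\cA'$ through $p$. If $c'_C$ is finite, then $\deg_C(\sigma)<T$, so $\sigma$ has nonzero entries on both halves of $C$. The two points of $C\cap C_0$ therefore lie in different gaps. Let $s_p$ be the sign from Lemma~\ref{lem:insert}(a), computed from the end of the gap on the side of $q(p)$. If $c'_C=\infty$, choose $s_p$ to be a value that some corner of $\sigma$ takes at $q(p)$. In both cases $s_p=\sigma(q(p))$ whenever the latter is nonzero. So $s$ is, through $q$, the restriction of a corner of $\sigma$ to a subset of $C_1$. Consequently $\deg_{C_0}(s)\le\deg_{C_1}(\sigma)\le e$.

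For $F\subseteq P$, let $K_F$ be the face of $Q(V\cap C_0)$ that equals $s$ on $F$ and $0$ elsewhere. If $\tau$ is a face of $A$ and $F=\{p\in P\mid\tau(p)=s_p\}$, then $\tau\subseteq K_F\subseteq A$ by Lemma~\ref{lem:insert}(a). Here $F\neq\varnothing$, because $\sigma\not\subseteq R(c')$. Hence $A$ is a union of faces $K_F$ with $F$ nonempty. Moreover $K_F\cap K_{F'}=K_{F\cup F'}$, and each $K_F\cap\Phi(a)$ is contractible by Lemma~\ref{lem:insert}(b). By (G), the complex $A\cap\Phi(a)$ is contractible, which proves the claim.

\smallskip
\emph{Step 4: conclusion.}
Let $W=X(c,e)\cup(R(\cE)\times\Phi(b_0))$. The complex $X(c,e)$ meets $R(c)\times\Phi(b_0)$ in $R(c)\times\Phi(e)$. So by~\eqref{eq:ind}, the complex $W$ is a deformation retract of $X(c,e)\cup(R(c)\times\Phi(b_0))$, and hence by~\eqref{eq:adj} of $X(b)$. By~\eqref{eq:adj} for $c'\in\cE$ and (G), it is also a deformation retract of
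\[X(c,e)\cup\bigcup_{c'\in\cE}X(c',b_0)=X(b)\cap X_J^e.\qedhere\]
\end{proof}

We now compare these complexes with polynomials. For $\theta>0$, define the odd map $\ev\colon\Sigma_d\to Q(V)$ by truncating the values of $f/\theta$ on $V$ to $[-1,1]$. From now on budgets are nonnegative. Theorem~\ref{thm:finite} consists of the two extreme cases of the next proposition, with $T=d+1$.

\begin{proposition}\label{prop:sphere}
Let $T>d$ and $|\cA|\ge d+2$. Let $\cD$ be a downward closed set of budgets such that
\[\{b\mid b_C>d\text{ for at most $d$ circles}\}\ \subseteq\ \cD\ \subseteq\ \{b\mid b_C\le d\text{ for some circle}\}.\]
For all sufficiently small $\theta$, the map $\ev$ is a homotopy equivalence $\Sigma_d\to X(\cD)$.
\end{proposition}

\begin{proof}
First we check that $\ev$ lands in $X(\cD)$. By compactness, for small $\theta$ each point $\ev(f)$ lies in the face $\sign(f_0)|_V$ of some $f_0\in\Sigma_d$. Suppose $f_0$ does not vanish identically on $C$. The number of its zeros in a gap, with multiplicity, is at least $z$ and has the parity of~\eqref{eq:gap}. So the face has degree at most $d$ along $C$. There are at most $d$ other circles.

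Next we show that $X(\cD)\subseteq X_\cA^d$ is a homotopy equivalence. Add the missing budgets $b$ one at a time, each after all smaller ones. At each step we attach $X(b)$ along $X_{<b}=\bigcup_{b'<b}X(b')$. Put $e=\min_Cb_C\le d$ and $J=\{C\mid b_C>e\}$. Since $b\notin\cD$, we have $|J|>d\ge e$. The complex $X(b)\cap X_J^e$ is contained in $X_{<b}$. By Proposition~\ref{prop:divide} it is a deformation retract of $X(b)$. By the same proposition for all $b'<b$, together with (G), it is a deformation retract of $X_{<b}$. So the homotopy type does not change at any step.

It therefore suffices to treat a single $\cD$. We take $X(\cD)=X_J^d$ for a set $J$ of $d+1$ circles. Let $N\subseteq V$ consist of the crossings among the circles of $J$, together with one more vertex on each of them (an antipodal pair for the even and odd types). Each circle of $J$ contains $2d+1$ points of $N$ for the unrestricted type and $2d+2$ otherwise. Counting gives $\dim Q(N)=\dim P_d$. A polynomial in $P_d$ that vanishes on $N$ vanishes on $d+1$ great circles, and so is zero. Thus evaluation on $N$ is a linear isomorphism.

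Consider the fiber of $X_J^d$ over a face $\sigma$ of $Q(N)$. It is the union, over $C\in J$, of the complexes $\{\tau\mid\deg_C(\sigma,\tau)\le d\}$, and these constrain pairwise disjoint sets of coordinates. If $\sigma$ vanishes on $N\cap C$, then it has more than $2d$ zeros on $C$, and the complex for $C$ is empty. Otherwise $\deg_C(\sigma)\le d$, by the number of points in $N\cap C$ and, for the even and odd types, by parity. The complex for $C$ is then contractible by Lemma~\ref{lem:insert}(b).

Hence the fiber is empty for $\sigma=0$, and by (G) it is contractible for all other $\sigma$. By (F), the projection $X_J^d\to\partial Q(N)$ is a homotopy equivalence. Its composition with $\ev$ has the same signs as $f\mapsto f|_N$, so it is homotopic to this linear isomorphism through maps that miss the origin. Thus $\ev$ is a homotopy equivalence.
\end{proof}

\section{From arrangements to curves}\label{sec:curves}

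By the Crofton formula, length is an average of degrees, so a large random arrangement should model $\cZ_{<L}$. We make this precise in three steps.
\begin{enumerate}
\item Section~\ref{ssec:local}: Small families in $\cZ_L$ can be contracted with little increase in length.
\item Section~\ref{ssec:random}: Random arrangements approximate $\cZ_L$.
\item Section~\ref{ssec:proof}: These two facts and Proposition~\ref{prop:sphere} give Theorem~\ref{thm:main}.
\end{enumerate}

\subsection{Contracting small families}\label{ssec:local}

Every $u\in\cZ$ of finite length is an $L^1$ limit of semialgebraic functions $v_j\in\cZ$ with $\len(v_j)\to\len(u)$. To construct them, average $u$ over $\mathrm{SO}(3)$ against nonnegative polynomial densities that concentrate at the identity. This gives polynomials $f_j\to u$ of the same type, whose total variation is no larger than that of $u$. The coarea formula then provides levels $a_j$ for which $v_j=\sign(f_j-a_j)$ works. For the odd type, we do this on a hemisphere and extend oddly. The length added along the equator tends to zero if we choose the equator so that, along a subsequence, $f_j\to u$ almost everywhere on it.

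Given a point $o\in S^2$, let $r$ be the distance to $o$, or to $\{\pm o\}$ for the even and odd types. Given also $v\in\cZ$, put
\[h_t(w)=\begin{cases}v&\text{on }\{r<t\},\\ w&\text{elsewhere,}\end{cases}\qquad 0\le t\le\max r.\]
This is a contraction of $\cZ$ to $v$ that does not increase the distance to $v$.

\begin{lemma}\label{lem:local}
Let $u\in\cZ$ have finite length, and let $\eta>0$. There are a point $o$, a semialgebraic $v\in\cZ$, and a neighborhood $O$ of $u$ such that $\|w-v\|_1<\eta$ and $\len(h_t(w))\le\len(w)+\eta$ for all $w\in O$ and all $t$.
\end{lemma}

\begin{proof}
Put $\gamma=\min(\eta,1)/15$. Only countably many round circles have positive $\mu_u$-measure. So we can choose $o$ such that $m(t)=\mu_u\{r<t\}$ is continuous on $\R$. Choose $0<\rho<\gamma$ with $m(t+\rho)-m(t)<\gamma$ for all $t$.

For the approximations $v_j$ above, $\mu_{v_j}\to\mu_u$ weakly. So we can choose $v$ with $\|v-u\|_1<\rho\gamma$ and $|\mu_v\{r<t\}-m(t)|<\gamma$ for all $t$. By lower semicontinuity at finitely many values of $t$, and monotonicity, there is a neighborhood $O$ of $u$ on which $\|w-v\|_1<2\rho\gamma$ and $\mu_w\{r<t\}>m(t)-\gamma$ for all $t$.

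Let $w\in O$ have finite length, let $g=\frac12|w-v|$, and let $g^-$ be the trace of $g$ on $\{r=t\}$ from the side $\{r<t\}$. For $0<t<\max r$,
\[\len(h_t(w))\le\mu_v\{r<t\}+\mu_w\{r\ge t\}+\int_{\{r=t\}}g^-.\]
If $t\le\rho$, the right-hand side is at most $2\gamma+\len(w)+4\pi\gamma$. If $t>\rho$, consider the vector field $\rho^{-1}(r-t+\rho)\nabla r$ on $B=\{t-\rho<r<t\}$. It has norm at most $1$ and divergence at most $2/\rho$. The divergence theorem gives
\[\int_{\{r=t\}}g^-\le|Dg|(B)+\frac2\rho\int_Bg\le\mu_w(B)+\mu_v(B)+2\gamma\le\mu_w(B)+5\gamma.\]
Therefore
\[\len(h_t(w))\le\len(w)-\mu_w\{r<t-\rho\}+\mu_v\{r<t\}+5\gamma\le\len(w)+8\gamma.\]
The case $t=\max r$ follows by lower semicontinuity.
\end{proof}

\begin{lemma}\label{lem:extend}
Given $k$, $L$, and $\eta>0$, there is an $\varepsilon>0$ with the following property. Let $K$ be a finite simplicial complex of dimension at most $k$, and let $K_0$ be a subcomplex containing all vertices. Suppose $\varphi\colon K_0\to\cZ_L$ is continuous and $\varphi(K_0\cap\Delta)$ has diameter less than $\varepsilon$ for every simplex $\Delta$. Then $\varphi$ extends to a map $K\to\cZ_{L+\eta}$ under which every simplex has an image of diameter less than $\eta$.
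\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Cover the compact space $\cZ_{L+\eta/2}$ by neighborhoods from Lemma~\ref{lem:local}, applied with $\eta/2$. Choose $\eta'<\eta/2$ so that $3\eta'$ is a Lebesgue number of this cover, and take $\varepsilon\le\eta'$ from the statement for $k-1$, $L$, and $\eta'$. Extend $\varphi$ over the $(k-1)$-skeleton. The boundary of each remaining simplex is mapped into one of the neighborhoods. View the simplex as the cone on its boundary, and extend by the corresponding contraction $h_t$.
\end{proof}

We draw two consequences. First, suppose $K_0$ is the vertex set and the values of $\varphi$ there are semialgebraic. We call the resulting extension a \emph{patchwork}. Each of its values is obtained from one of finitely many semialgebraic functions by at most $k$ operations $h_t$, taken from a finite list of contractions. So its values belong to one semialgebraic family. By subdividing $K$ and approximating at the vertices, we can approximate any map $K\to\cZ_L$ uniformly by patchworks in $\cZ_{L+\eta}$. If $K$ has a free simplicial involution and the map is odd, we make our choices on one simplex of each pair and negate them on the other. The patchwork is then odd.

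Second, regard $\cZ$ as a subset of the space $\mathcal M$ of signed measures on $S^2$, with the norm
\[\|\nu\|_*=\sup\Bigl\{\int g\,d\nu\ \Big|\ |g|\le1,\ \mathrm{Lip}(g)\le1\Bigr\}.\]
On the compact set $\cZ_L$, this metric is uniformly equivalent to the $L^1$ metric.

\begin{corollary}\label{cor:nbhd}
Given a finite complex $K$ and $L<L'$, there is an $\varepsilon>0$ such that two maps $K\to\cZ_L$ that are homotopic within the $\varepsilon$-neighborhood of $\cZ_L$ in $\mathcal M$ are homotopic in $\cZ_{L'}$.
\end{corollary}

\begin{proof}
Triangulate $K\times[0,1]$ finely. Keep the two maps on $K\times\{0,1\}$, and send every other vertex to a point of $\cZ_L$ nearest to its image under the homotopy. Now apply Lemma~\ref{lem:extend}.
\end{proof}

\subsection{Random arrangements}\label{ssec:random}

Fix $\lambda$ with $d<\lambda<d^+$. Choose a sequence of great circles independently and uniformly. Let $\cA_n$ consist of the first $n$, let $V_n$ be the set of their crossings, and put $T=\lfloor\sqrt n\rfloor$. Almost surely these are arrangements for large $n$, the circles are equidistributed, and hence the sets $V_n$ are equidistributed in $S^2$.

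Let $Y_n\subseteq Q(V_n)$ be the union of the faces $\sigma$ with
\[\frac1n\sum_{C\in\cA_n}\min(\deg_C(\sigma),T)\le\lambda.\]
Suppose $n$ is large. Then each such face has degree less than $d^+$, and hence at most $d$, along some circle. Also $nd+dT\le\lambda n$. So Proposition~\ref{prop:sphere} applies, and $\ev\colon\Sigma_d\to Y_n$ is a homotopy equivalence for suitable $\theta=\theta_n\to0$. It is an odd map of free $\Z/2\Z$-complexes, so it has an odd homotopy inverse.

Define $\iota\colon Q(V_n)\to\mathcal M$ by
\[\iota(y)=\frac{4\pi}{|V_n|}\sum_{p\in V_n}y(p)\,\delta_p.\]

\begin{lemma}\label{lem:random}
Let $\varphi\colon K\to\cZ_{L_0}$ be a patchwork, with $L_0<2\pi\lambda$. Almost surely the following hold as $n\to\infty$.
\begin{enumerate}[(a)]
\item The maps $\iota\circ\ev$ converge uniformly to $\sign\colon\Sigma_d\to\mathcal M$.
\item For large $n$ there are maps $\alpha_n\colon K\to Y_n$ such that $\iota\circ\alpha_n\to\varphi$ uniformly. They are odd if the patchwork is.
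\item The distance from $\iota(y)$ to $\cZ_{2\pi\lambda}$ tends to zero, uniformly over $y\in Y_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundaries of the sets in a semialgebraic family have neighborhoods of uniformly small area. So the equidistribution of $V_n$ is uniform over such a family. Applying this to the sets $\{f>0\}$ and $\{|f|<\theta\}$ gives (a).

For (b), let $k=\dim K$. Almost surely, $V_n$ avoids the discontinuities of the finitely many functions $v$ used to build $\varphi$. Moreover, each distance function $r$ used takes values in $(0,\max r)$ on $V_n$, and these values are distinct up to the symmetry. Choose $\vartheta>0$ so that for each $r$ the distinct intervals $[r(p)-\vartheta,r(p)+\vartheta]$ are disjoint and lie in $(0,\max r)$.

We build $\alpha_n$ by the same induction as $\varphi$. At the vertices of $K$ we restrict $\varphi$ to $V_n$. In place of $h_t$ we use the contraction of $Q(V_n)$ that moves the coordinate at $p$ linearly to $v(p)$ while $t$ crosses the interval around $r(p)$. For each $x\in K$, at all but at most $2k$ points of $V_n$ the function $\varphi(x)$ is locally constant and agrees with $\alpha_n(x)$. This gives $\iota\circ\alpha_n\to\varphi$ uniformly. It also shows that the smallest face $\sigma$ containing $\alpha_n(x)$ satisfies
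\[\frac1n\sum_C\min(\deg_C(\sigma),T)\le\frac1n\sum_C\deg_C(\varphi(x))+\frac{4kT}n.\]
The functions $C\mapsto\deg_C(\varphi(x))$ belong to a bounded semialgebraic family, so they obey the uniform law of large numbers~\cite{VC}. By the Crofton formula, the right-hand side is at most $L_0/2\pi+o(1)$, uniformly in $x$. Hence $\alpha_n$ maps into $Y_n$ for large $n$.

For (c), let $y_n\in Y_n$ for $n$ in some infinite set. We find a subsequence along which $\iota(y_n)$ converges to a point of $\cZ_{2\pi\lambda}$. Let $\sigma_n$ be a face of $Y_n$ containing $y_n$, and call a circle \emph{good} if $\deg_C(\sigma_n)<T$. All but $\lambda n/T$ circles are good, and a good circle carries fewer than $2T$ zeros. So $\sigma_n$ has $o(n^2)$ zeros, and we may assume that $y_n$ is a corner.

On each good circle $C$, extend $y_n$ to a step function $g\colon C\to\{\pm1\}$ with $2j$ jumps, where $j=\deg_C(y_n)$ and no jump is at a vertex. Such data form a point of the compact space $\cG_j$ whose points consist of a parametrized great circle, an initial sign, and jump times $0\le t_1\le\dots\le t_{2j}\le2\pi$. Give each good circle mass $1/n$. This defines measures on $\cG=\bigsqcup_j\cG_j$, which are tight because the integral of $j$ is at most $\lambda$. A subsequence converges weakly to a probability measure $\nu$. Under $\nu$ the circle is uniformly distributed, and $\int j\,d\nu\le\lambda$.

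Let $(C,g)$ and $(C',g')$ be independent with law $\nu$, and let $x$ be a random one of the two points of $C\cap C'$. Since each circle is uniform and independent of the other pair, $x$ is almost surely not a jump point of either function. So the values of $g$ and $g'$ at the crossings are almost everywhere continuous functions on $\cG\times\cG$. They agree for each $n$. Passing to the limit, we obtain
\[g(x)=g'(x)\ \text{ almost surely},\qquad \iota(y_n)\to4\pi\,\mathbb E[g(x)\delta_x].\]

Let $\bar g(C,\cdot)$ be the conditional mean of $g$ given $C$. By independence, $\bar g(C,x)\,\bar g(C',x)=1$ almost surely. The point $x$ is uniform on $S^2$, and given $x$ the pair $(C,C')$ has an almost everywhere positive density on the pairs of great circles through $x$. Hence $\bar g(C,x)=u(x)$ almost surely, for a measurable function $u\colon S^2\to\{\pm1\}$.

It follows that $\nu$-almost surely $g=u$ almost everywhere on $C$. Therefore $\iota(y_n)\to u$, so $u$ has the right symmetry type, and the Crofton formula gives $\len(u)\le2\pi\int j\,d\nu\le2\pi\lambda$.
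\end{proof}

\subsection{The homotopy type of the sublevel sets}\label{ssec:proof}

\begin{proposition}\label{prop:lift}
Let $2\pi d<L\le2\pi d^+$, let $K$ be a finite simplicial complex, and let $\varphi\colon K\to\cZ_{<L}$ be continuous.
\begin{enumerate}[(a)]
\item The map $\varphi$ is homotopic in $\cZ_{<L}$ to $\sign\circ\psi$ for some $\psi\colon K\to\Sigma_d$.
\item If $K$ has a free simplicial involution and $\varphi$ is odd, then there is an odd map $K\to\Sigma_d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\lambda>d$ with $\sup\len\circ\varphi<2\pi\lambda<L$. Take $\varepsilon$ from Corollary~\ref{cor:nbhd}, for the levels $2\pi\lambda<L'$ with some $L'<L$. Approximate $\varphi$ by a patchwork whose lengths have supremum less than $2\pi\lambda$, and apply Lemma~\ref{lem:random}. We obtain an $n$ and a map $\alpha\colon K\to Y_n$ such that $\iota\circ\alpha$ is $\varepsilon$-close to $\varphi$, the map $\iota\circ\ev$ is $\varepsilon$-close to $\sign$, and $\iota(Y_n)$ lies in the $\varepsilon$-neighborhood of $\cZ_{2\pi\lambda}$.

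Let $\psi$ be $\alpha$ followed by an odd homotopy inverse of $\ev$. Within that neighborhood,
\[\varphi\ \simeq\ \iota\circ\alpha\ \simeq\ \iota\circ\ev\circ\psi\ \simeq\ \sign\circ\psi,\]
where the outer homotopies are linear. Corollary~\ref{cor:nbhd} gives (a). In the situation of (b) we may take $\alpha$ to be odd, and then $\psi$ is odd.
\end{proof}

\begin{theorem-main}
For each symmetry type and for $2\pi d<L\le 2\pi d^+$, the map $\sign\colon\Sigma_d\to\cZ_{<L}$ is a weak homotopy equivalence.
\end{theorem-main}

\begin{proof}
Write $Z=\cZ_{<L}$ and $M=\dim\Sigma_d$. Note that $M=0$ or $M\ge2$. The space $Z$ is not weakly contractible. Otherwise it would receive an odd map from $S^{M+1}$, and Proposition~\ref{prop:lift}(b) would contradict the Borsuk--Ulam theorem.

Suppose $M=0$. By Proposition~\ref{prop:lift}(a), every map from a connected finite complex to $Z$ is homotopic to one of the two constants $\pm1$. So every path component is weakly contractible and contains $+1$ or $-1$. As $Z$ is not weakly contractible, there are exactly two components.

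Suppose $M\ge2$. By Proposition~\ref{prop:lift}(a), the space $Z$ is $(M-1)$-connected and $\sign$ is surjective on integral homology. Assume that the image of the fundamental class has finite order $q$. By the Hurewicz theorem, $\sign$ extends over the complex $K$ obtained from $\Sigma_d$ by attaching an $(M+1)$-cell with degree $q$. This extension factors through $\Sigma_d$ up to homotopy, so it vanishes on $H_M(K)=\Z/q\Z$. Then $\sign$ is zero on $H_M$, and $Z$ is acyclic and simply connected. This is a contradiction.

Thus $\sign$ is a homology isomorphism between simply connected spaces, and hence a weak homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
A mod $2$ cycle in $S^2$ is the boundary of $\{u=1\}$ for a function $u$ that is unique up to sign. This identifies the cycle space, with its flat topology, with $\cZ/\pm$. A cycle in $\RP^2$ lifts to an antipodally symmetric cycle of twice the length. The corresponding $u$ is even if the cycle is null-homologous, and odd otherwise. The map $\sign$ is odd and both involutions are free, so the weak equivalence of Theorem~\ref{thm:main} descends to the quotients.
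\end{proof}

\section{A map from thickenings of the sphere to polynomials}\label{sec:vr}

We separate a measure from its antipodal image by a weighted Voronoi diagram, of the kind used in optimal transport for the squared distance.

\begin{theorem-vr}
Let $d$ be odd and $r<\pi-\frac{4}{d+2}$. Then there is a continuous odd map $\vrm{S^2}{r}\to S^{\binom{d+2}{2}-1}$.
\end{theorem-vr}

\begin{proof}
Choose $\delta$ with $\frac4{d+2}<\delta<\pi-r$. Take a finite set $W=-W\subseteq S^2$ and a symmetric Lipschitz partition of unity $(\psi_w)_{w\in W}$, where $\psi_w$ is supported within distance $\frac12(\pi-r-\delta)$ of $w$. Then $\mu\mapsto\sum_w(\int\psi_w\,d\mu)\,w$ is a continuous odd map from $\vrm{S^2}{r}$ to the finite complex $K=\vr{W}{\pi-\delta}$, on which the involution is free.

For $\mu=\sum_x\lambda_x\,x\in K$, put
\[F(y)=\max_{x\in\supp(\mu)}\Bigl(\log\lambda_x-\tfrac12\dist(x,y)^2\Bigr),\qquad u_\mu(y)=\sign\bigl(F(y)-F(-y)\bigr).\]
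For $z=\pm x$ with $x\in\supp(\mu)$, let $f_z=\log\lambda_x-\frac12\dist(z,\cdot)^2$, and let $D_z$ be the cell on which $f_z$ is the largest of these functions. Then $u_\mu=1$ on the cells of $\supp(\mu)$, and $u_\mu=-1$ on the cells of $-\supp(\mu)$.

Away from $-z$ the function $f_z$ is analytic, with $\nabla f_z(y)=\exp_y^{-1}(z)$ and $-\Delta f_z=1+\rho\cot\rho\le2$, where $\rho=\dist(z,y)$. Since $\exp_y$ is $1$-Lipschitz,
\[|\nabla f_z-\nabla f_{z'}|\ge\dist(z,z').\]
In particular, ties occur only along curves. As $F$ depends continuously on $\mu$, the map $\mu\mapsto u_\mu$ is a continuous odd map from $K$ to the space $\cZ$ of odd type.

Apply the divergence theorem to $\nabla f_z$ on each cell, and add the results. The finitely many singular points contribute nothing, because the gradients are bounded. We obtain
\[\sum_{\{z,z'\}}\int_{\partial D_z\cap\partial D_{z'}}|\nabla f_z-\nabla f_{z'}|=-\sum_z\int_{D_z}\Delta f_z\le8\pi.\]
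Points of $\supp(\mu)$ and points of $-\supp(\mu)$ are at distance at least $\delta$. Hence $\len(u_\mu)\le8\pi/\delta<2\pi(d+2)$. Proposition~\ref{prop:lift}(b) now gives an odd map from $K$ to $\Sigma_d\cong S^{\binom{d+2}2-1}$.
\end{proof}

\section{Conclusion}

On the round sphere and the round projective plane, polynomials account for the entire topology of the space of short curves, at every length. The homotopy type changes only at the lengths of unions of closed geodesics. This is the two-dimensional counterpart of the description of thickenings of the circle by trigonometric polynomials.

For the thickenings $\vrm{S^2}{r}$ themselves we obtain odd maps to spheres of polynomials, but not their homotopy types. Our deformations may also increase length by an arbitrarily small amount, which is why Theorem~\ref{thm:main} is stated for $\cZ_{<L}$. We do not know whether the compact space $\cZ_{2\pi d}$ is itself homotopy equivalent to $\Sigma_d$.

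\begin{thebibliography}{99}

\bibitem{AAF} M.~Adamaszek, H.~Adams, and F.~Frick. Metric reconstruction via optimal transport. \emph{SIAM J. Appl. Algebra Geom.} 2 (2018).

\bibitem{Poly} H.~Adams, J.~Bush, N.~Clause, F.~Frick, et al. Gromov--Hausdorff distances, Borsuk--Ulam theorems, and Vietoris--Rips complexes. arXiv:2301.00246.

\bibitem{ABF} H.~Adams, J.~Bush, and F.~Frick. Metric thickenings, Borsuk--Ulam theorems, and orbitopes. \emph{Mathematika} 66 (2020). arXiv:1907.06276.

\bibitem{ABF2} H.~Adams, J.~Bush, and F.~Frick. The topology of projective codes and the distribution of zeros of odd maps. arXiv:2106.14677.

\bibitem{Aiex} N.~S. Aiex. The width of ellipsoids. arXiv:1601.01032.

\bibitem{Alm} F.~J. Almgren. The homotopy groups of the integral cycle groups. \emph{Topology} 1 (1962).

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

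\bibitem{Bax} R.~J. Baxter. \emph{Exactly Solved Models in Statistical Mechanics}. Academic Press, 1982.

\bibitem{Bjo} A.~Bj\"orner. Topological methods. In \emph{Handbook of Combinatorics}, Elsevier, 1995.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis. The $p$-widths of a surface. \emph{Publ. Math. IH\'ES} 137 (2023). arXiv:2107.11684.

\bibitem{Cos} M.~Cossarini. \emph{Discrete surfaces with length and area and minimal fillings of the circle}. PhD thesis, IMPA, 2018.

\bibitem{Gro} M.~Gromov. Dimension, non-linear spectra and width. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem{Guth} L.~Guth. Minimax problems related to cup powers and Steenrod squares. \emph{Geom. Funct. Anal.} 18 (2009).

\bibitem{GL} L.~Guth and Y.~Liokumovich. Parametric inequalities and Weyl law for the volume spectrum. \emph{Geom. Topol.} 29 (2025), 863--902.

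\bibitem{LMW} S.~Lim, F.~M\'emoli, and Q.~Wang. Gromov--Hausdorff distances between spheres: asymptotics and Vietoris--Rips coindex bounds. arXiv:2609.07778.

\bibitem{Mac} J.~Machacek. Boundary measurement and sign variation in real projective space. arXiv:1909.04640.

\bibitem{MK} J.~Marx-Kuo. The $p$-widths of $\RP^2$. arXiv:2501.13311.

\bibitem{MW} F.~M\'emoli and Q.~Wang. Critical diameters and Vietoris--Rips filtrations. arXiv:2609.33009.

\bibitem{Moy} M.~Moy. Vietoris--Rips metric thickenings of the circle. \emph{J. Appl. Comput. Topol.} 7 (2023).

\bibitem{SZ} B.~Sturmfels and G.~M. Ziegler. Extension spaces of oriented matroids. \emph{Discrete Comput. Geom.} 10 (1993).

\bibitem{Tab} S.~Tabachnikov. Converse Sturm--Hurwitz--Kellogg theorem and related results. arXiv:0710.5902.

\bibitem{VC} V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.} 16 (1971).

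\end{thebibliography}

\end{document}
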